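# The ideal intersection property for reduced crossed products by arbitrary discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kennedy, Kroell and Sehnem characterized the ideal intersection property for C\*-dynamical systems over FC-hypercentral groups. We characterize it for all discrete groups and all C\*-algebras. For countable solvable groups and finitely generated linear groups, our criterion reduces to a condition on a compact $G$-space. We determine exactly the finitely generated linear groups for which the Kennedy–Kroell–Sehnem criterion remains valid, and we prove that it is valid for hyperbolic groups, mapping class groups and $\mathrm{Out}(F_n)$. Finally, we construct a simple twisted group C\*-algebra with more than one trace, answering a question of Bédos and Omland.

## 1. Introduction

Let a discrete group $G$ act by $\alpha$ on a C\*-algebra $A$. The system has the *ideal intersection property* (IP) if every nonzero ideal of $A\rtimes_rG$ has nonzero intersection with $A$. The crossed product is simple exactly when IP holds and $A$ has no nontrivial invariant ideal. Problem 2 of [KKS] asks for a characterization of IP.

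We write $B=I(A)$ for the injective envelope, $B_G=I_G(A)$ for the equivariant injective envelope, and $Z=Z(B)=C(Y)$. The space $Y$ is the Stone space of the Boolean algebra of regular ideals of $A$. A *pseudo-expectation* is an equivariant unital completely positive (ucp) map $\tilde A\rtimes_rG\to B_G$ that fixes $A$.

### Previous results

For commutative $A$, IP was characterized by Kawabe [Kaw], extending Kennedy's criterion for C\*-simplicity [Ken]. For minimal actions this was recently sharpened in [HK, BrK, Bo].

For general $A$, Kennedy and Schafhauser [KS] showed that IP holds if and only if all pseudo-expectations are faithful. This is a condition on the crossed product itself. They obtained a dynamical criterion when a cohomological obstruction vanishes.

Without that assumption, the best result I know is [KKS, Theorem 9.3], which extends work of Geffen and Ursu [GU]. It says that, **for FC-hypercentral $G$**, IP is equivalent to uniqueness of the pseudo-expectation and to the following condition.

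> **(K)** Let $q\in Z$ be a nonzero projection whose translates are pairwise equal or orthogonal, and let $H$ be its stabilizer. Then no $r\in FC(H)\setminus\{e\}$ is implemented on $Bq$ by a $C_H(r)$-invariant unitary of $Bq$.

Here $FC(H)$ is the subgroup of elements with finite conjugacy class. We write $FCH(H)$ for the FC-hypercentre.

### The inner data of an action

For each $g\in G$ there are a projection $p_g\in Z$ and a unitary $u_g\in Bp_g$ such that
$$\{x\in B: xb=\alpha_g(b)x\ \text{ for all } b\in B\}=Zu_g. \tag{1.1}$$
Thus $Bp_g$ is the largest summand on which $\alpha_g$ is inner. This follows from [H1, Proposition 5.1] and polar decomposition. Take $u_e=1$ and put
$$N_y=\{g:p_g(y)=1\},\qquad \sigma(g,h)=u_h^*u_g^*u_{gh},\qquad \chi(g,s)=\alpha_g(u_s)^*u_{gsg^{-1}}.$$
By (1.1), $\sigma$ and $\chi$ take values in $Z$. Each $N_y$ is a subgroup, $N_{gy}=gN_yg^{-1}$, and $\sigma_y=\sigma(\cdot,\cdot)(y)$ is a scalar 2-cocycle on $N_y$.

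We extend a unitary $\sigma_y$-representation $\rho$ of $N_y$ by zero to all of $G$. Its translate $g\rho$ is the $\sigma_{gy}$-representation of $N_{gy}$ given by
$$(g\rho)(s)=\chi(g^{-1},s)(y)\,\rho(g^{-1}sg).$$

**Definition.** A *confined family* consists of a nonempty clopen set $V\subseteq Y$ and, for each $y\in V$, a nonzero $\sigma_y$-representation $\rho_y$ of $N_y$ induced from an amenable subgroup. We require that there be a finite set $F\subseteq G\setminus\{e\}$ and scalars $\kappa_s$ such that
$$\operatorname{Re}\sum_{s\in F}\kappa_s\,(g\rho_y)(s)\ \ge\ 1\qquad\text{whenever } y\in V \text{ and } gy\in V. \tag{1.2}$$

Inequality (1.2) forces the corresponding conjugates of the inducing subgroups to meet $F$. It is therefore a projective counterpart of confinement in [Ken, Kaw].

The elements $w_g=u_g^*\lambda_g\in B\rtimes_rG$ commute with $B$. Writing $\gamma_g=\operatorname{Ad}\lambda_g$, we have
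$$w_gw_h=\sigma(g,h)w_{gh},\qquad w_g^*\in Zw_{g^{-1}},\qquad \gamma_g(w_s)=\chi(g,s)w_{gsg^{-1}}.$$
Hence $C=\overline{\operatorname{span}}\bigcup_g Zw_g$ is a $G$-C\*-algebra. It is an algebra of sections of the family $C^*_r(N_y,\sigma_y)$, and it depends only on the $G$-space $Y$ and on $(N_y)$, $\sigma$ and $\chi$.

### New results

**Theorem A.** *For every discrete group $G$ and every $G$-C\*-algebra $A$, the following are equivalent.*

1. *$(A,G)$ has IP.*
2. *Every nonzero $G$-invariant ideal of $C$ has nonzero intersection with $Z$.*
3. *There is no confined family.*

If $A$ is prime, then $Y$ is a point and $N$ is the normal subgroup of elements acting by quasi-inner automorphisms. In that case IP holds if and only if $C^*_r(N,\sigma)$ is $G$-simple.

The problem contains the simplicity problem for all twisted group algebras. Indeed, $A=\mathcal K(\ell^2G)$ with $\alpha=\operatorname{Ad}\lambda_{\bar\sigma}$ gives $C=C^*_r(G,\sigma)$, with $\gamma$ inner. For twisted algebras of amenable groups, Theorem A alone gives no further reduction. The next two theorems eliminate representations from the criterion for large classes of groups.

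We say that $G$ is of

- *class (L)* if it embeds in $GL_n(k)$ for a finitely generated field $k$, as every finitely generated linear group does;
- *class (P)* if it is countable and its amenable subgroups are virtually polycyclic.

In Section 4 we attach to each relevant subgroup $N$ a characteristic FC-subgroup $\mathfrak z(N)$. "Generic" means outside a meagre set.

**Theorem B.** *Let $G$ be countable and either virtually solvable, FC-hypercentral, of class (L), or of class (P). There is a canonical extension of compact $G$-spaces $\widehat Y\to Y$ whose fibre over a generic $y$ is the spectrum of the centre of $C^*(\mathfrak z(N_y),\sigma_y)$. The system has IP if and only if no proper closed invariant subset of $\widehat Y$ maps onto $Y$.*

*In particular, $C_r^*(G,\sigma)$ is simple if and only if $G$ acts minimally on the spectrum of the centre of $C^*(\mathfrak z(G),\sigma)$.*

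**Theorem C.** *For $G$ of class (L) or (P), the following are equivalent.*

1. *For every $G$-C\*-algebra, IP, (K) and uniqueness of the pseudo-expectation are equivalent.*
2. *For every commutative $G$-C\*-algebra, (K) implies IP.*
3. *$G$ has no nontrivial amenable ICC subgroup.*

Consequently [KKS, Theorem 9.3] holds verbatim for hyperbolic groups, mapping class groups of finite type surfaces and $\mathrm{Out}(F_n)$, whose amenable subgroups are finitely generated and virtually abelian. It also holds for some amenable groups that are not FC-hypercentral (Example 6.3).

In general, uniqueness of the pseudo-expectation does not characterize IP.

**Theorem D.** *There are a countable metabelian group $\Gamma$ and a $\{\pm1\}$-valued 2-cocycle $\sigma$ such that $C^*_r(\Gamma,\sigma)$ is simple and has more than one tracial state. Moreover, $\Gamma$ acts on a simple unital C\*-algebra with simple crossed product and more than one pseudo-expectation.*

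This answers negatively the question of Bédos and Omland whether simplicity of $C_r^*(G,\sigma)$ implies uniqueness of the trace [BO2, §2.3 and Question 2.2]. It also shows that some extra hypothesis is needed to deduce uniqueness of the pseudo-expectation from simplicity; compare [AKN].

**Sources of ideas.** Passing to the algebra $C$ has precedents for finite groups [Rie, H2] and for prime rings [MP]. The subgroup $\mathfrak z$ is modelled on Zalesskii's subgroup from the theory of group rings [Pas, Chapter 9]. The Bessel inequality below comes from [BO1, GU, KKS], and the end of the proof of Proposition 6.1 adapts [KKS, §4].

## 2. Preliminaries

We use the following known results.

- **(F1)** The algebras $B\subseteq B_G=I_G(B)$ are injective, hence monotone complete, so their centres have extremally disconnected spectra. The algebra $B_G$ is $G$-injective. It is also rigid: the identity is its only equivariant ucp self-map fixing $A$ [H2].
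- **(F2)** $(A,G)$ has IP if and only if $(B,G)$ does [Bry; KS, Theorem 5.5]. Unitization is harmless, because $A\rtimes_rG$ is an essential ideal of $\tilde A\rtimes_rG$.
- **(F3)** Uniqueness of the pseudo-expectation implies IP [KS, Theorem 6.6].
- **(F4)** For any $G$, (K) holds if and only if every nonzero *regular* ideal of $A\rtimes_rG$ meets $A$ nontrivially. Moreover, (K) holds for $A$ if and only if it holds for $B_G$ [KKS, Theorem 6.7 and Proposition 4.8].

Every Borel subset of an extremally disconnected compact space differs from a unique clopen set by a meagre set. A projection at distance less than $1$ from an ideal belongs to that ideal.

Let $E:B\rtimes_rG\to B$ be the canonical faithful expectation, so that $E(C)=Z$. The GNS representation of the state $c\mapsto E(c)(y)$ is a surjection
$$C\to C_y:=C^*_r(N_y,\sigma_y),\qquad c\mapsto c_y.$$
It sends $w_g$ to the canonical unitary if $g\in N_y$, and to $0$ otherwise. We have
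$$\|c\|=\sup_y\|c_y\|,\qquad \|c_y\|\le t\iff E(d^*c^*cd)(y)\le t^2E(d^*d)(y)\ \text{ for all }d\in C. \tag{2.1}$$
In particular, $y\mapsto\|c_y\|$ is lower semicontinuous.

For $b\in B$, let $b(y)$ be its image modulo the ideal generated by $\{z\in Z:z(y)=0\}$. Then $\|b(y)\|=\inf\|bq\|$, where $q$ runs over the projections in $Z$ with $q(y)=1$. We use the same notation for $B_G$ over its centre.

**Lemma 2.1.** *If $b\in B$ and $\|b\|=1$, then $\|b(y)\|\ge\frac12$ on a nonempty clopen set.*

*Proof.* Otherwise the central projections $q$ with $\|bq\|<\frac12$ have supremum $1$. They all annihilate the nonzero element $(|b|-\frac12)_+$, which is impossible in a monotone complete algebra. ∎

Write $Z(B_G)=C(X)$.

**Lemma 2.2.** *We have $B'\cap B_G=C(X)$, and every stabilizer $G_\xi$, $\xi\in X$, is amenable.*

*Proof.* Embed $B$ in the $G$-injective algebra $\ell^\infty(G,B)$ by $b\mapsto(\alpha_g^{-1}(b))_g$. Choose equivariant ucp maps $i:B_G\to\ell^\infty(G,B)$ and $P:\ell^\infty(G,B)\to B_G$ fixing $B$. By rigidity, $Pi=\mathrm{id}$. The inequalities
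$$x^*x=Pi(x^*x)\ge P(i(x)^*i(x))\ge x^*x$$
put $i(B_G)$ in the multiplicative domain of $P$. Hence $P$ maps the centre $\ell^\infty(G,Z)$ into $C(X)$.

If $x$ commutes with $B$, so does $i(x)$. Then $i(x)\in\ell^\infty(G,Z)$, and $x=Pi(x)$ is central. Finally, $f\mapsto P(f)(\xi)$ is a $G_\xi$-invariant mean on $\ell^\infty(G)$. ∎

By (F1), every pseudo-expectation for $A$ or for $B$ extends to an equivariant conditional expectation $\phi:B_G\rtimes_rG\to B_G$.

**Lemma 2.3.** *For such $\phi$, put $x_g=\phi(\lambda_g)$ and $f_g=x_gx_g^*$.*

1. *$f_g=x_g^*x_g\in C(X)$ and $\alpha_h(x_g)=x_{hgh^{-1}}$.*
2. *If $f_g(\xi)\ne0$, then $g\xi=\xi$.*
3. *If $M\le G$ and $f_m(\xi)=0$ for all $m\in M\setminus\{e\}$, then $\sum_{s\in gM}f_s(\xi)\le1$ for every $g\in G$.*

*Proof.* The formula for $\alpha_h(x_g)$ is equivariance. Since $x_gb=\alpha_g(b)x_g$ for $b\in B_G$, both $x_g^*x_g$ and $x_gx_g^*$ are central. Hence $(x_g^*x_g)^2=(x_g^*x_g)(x_gx_g^*)=(x_gx_g^*)^2$, which proves (1).

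For central $z$ we get $(z-\alpha_g(z))f_g=0$, which proves (2).

For a finite set $F\subseteq gM$, put $a=1-\sum_{s\in F}\lambda_sx_s^*$. Then
$$0\le\phi(a^*a)=1-2\sum_{s\in F}f_s+\sum_{s,t\in F}x_sx_{s^{-1}t}x_t^*.$$
At $\xi$ the terms with $s\ne t$ vanish, which proves (3). ∎

## 3. Proof of Theorem A

By (F2) we may work in $B\rtimes_rG$. For a nonempty clopen set $V$, a finite set $F\subseteq G\setminus\{e\}$ and scalars $\kappa_s$, put
$$h=1_V\Big(\operatorname{Re}\sum_{s\in F}\kappa_sw_s-1\Big)\in C. \tag{3.1}$$
Since $E(h)=-1_V$, the negative part $h_-$ is nonzero.

**Lemma 3.1.** *If IP fails, then $C$ has an invariant ideal $J$ with $J\cap Z=0$ that contains $h_-$ for some $h$ of the form (3.1).*

*Proof.* Let $K$ be a nonzero ideal of $B\rtimes_rG$ with $K\cap B=0$. Let $\Phi$ be the cone of completely positive $B$-bimodule maps $B\rtimes_rG\to B$ that vanish on $K$. We do not require equivariance.

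By injectivity, $\Phi$ contains a conditional expectation. It is stable under $\phi\mapsto\phi(c^*\,\cdot\,c)$ for $c\in C$, and under $\phi\mapsto\alpha_g^{-1}\phi\gamma_g$. Consequently
$$J=\{c\in C:\phi(c^*c)=0\text{ for all }\phi\in\Phi\}$$
is an invariant ideal of $C$ with $J\cap Z=0$.

Each $\phi\in\Phi$ maps $C$ into $Z$. By (1.1), $\phi(\lambda_s)\in Zu_s$, so
$$\phi(b\lambda_s)=bu_s\phi(w_s)\qquad(b\in B). \tag{3.2}$$

Choose a positive $x\in K$ such that $b=E(x)$ has norm one. Let $U$ be a clopen set given by Lemma 2.1 for $b$. Choose a finite set $F\subseteq G\setminus\{e\}$ and elements $b_s\in B$ with
$$\Big\|x-b-\sum_{s\in F}b_s\lambda_s\Big\|<\tfrac14.$$

Fix $y\in U$. If $\phi\in\Phi$ and $\phi(1)(y)=1$, then $a\mapsto\phi(a)(y)$ is ucp and kills $x$. Since $\|b(y)\|\ge\frac12$, equation (3.2) gives
$$\sum_{s\in F}\|b_s\|\,|\phi(w_s)(y)|\ge\tfrac14.$$
The vectors $(\phi(w_s)(y))_{s\in F}$ arising from such $\phi$ therefore form a bounded convex subset of $\mathbb C^F$ whose closure misses $0$. By separation there is $\kappa\in\mathbb Q(i)^F$ with
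$$\phi\Big(\operatorname{Re}\sum_{s\in F}\kappa_sw_s-1\Big)(y)\ge0\qquad\text{for all }\phi\in\Phi. \tag{3.3}$$
Here a general $\phi$ is handled by rescaling; if $\phi(1)(y)=0$, then $\phi(\cdot)(y)=0$.

For fixed $\kappa$, condition (3.3) is closed in $y$. By Baire's theorem, a single $\kappa$ works on a nonempty clopen set $V$. The corresponding $h$ satisfies $\phi(h)\ge0$ for all $\phi\in\Phi$. Applying this to the map $\phi(h_-^{1/2}\,\cdot\,h_-^{1/2})\in\Phi$ gives $-\phi(h_-^2)\ge0$. Thus $h_-\in J$. ∎

**Lemma 3.2.** *Let $J$ be an invariant ideal of $C$ with $J\cap Z=0$. Then the ideal $K_J$ it generates in $B\rtimes_rG$ satisfies $K_J\cap B=0$.*

*Proof.* Since $J$ is invariant and commutes with $B$, the ideal $K_J$ is the closed span of $J\cdot(B\rtimes_rG)$. Suppose that $b\in K_J\cap B$ has norm one. Using an approximate unit of $J$, choose $j\in J$ such that $c=1-j$ satisfies $\|bc\|\le\frac14$. For $d\in C$,
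$$b^*b\,E(d^*c^*cd)=E\big(d^*(bc)^*(bc)d\big)\le\tfrac1{16}E(d^*d).$$
Evaluate this on the set $U$ given by Lemma 2.1. By (2.1), $\|c_y\|\le\frac12$ for $y\in U$, so $\|1_U-1_Uj\|\le\frac12$. Hence $1_U\in J$, a contradiction. ∎

These two lemmas prove (1)⇔(2).

**(3)⇒(1).** Suppose that IP fails, and take $J$ and $h$ from Lemma 3.1. By Lemma 3.2, $B$ embeds in $(B\rtimes_rG)/K_J$. By $G$-injectivity there is a pseudo-expectation $\phi$ for $B$ that kills $J$. Lemma 2.2 gives $\phi(C)\subseteq C(X)$ and $Z\subseteq C(X)$.

For $y\in V$, choose $\xi\in X$ over $y$. Let $\rho_y$ be the GNS representation of the state $\omega(c)=\phi(c)(\xi)$ on $C$, with cyclic vector $v$. It sends $z\in Z$ to the scalar $z(y)$, so $s\mapsto\rho_y(w_s)$ is a $\sigma_y$-representation of $N_y$, extended by zero.

By Lemmas 2.2 and 2.3, $\omega(w_s)$ vanishes outside the amenable group $H=G_\xi\cap N_y$. Consider the closed span of $\{\rho_y(w_s)v:s\in H\}$. Its translates by distinct cosets in $N_y/H$ are orthogonal, and together they span the representation space. Thus $\rho_y$ is induced from $H$.

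Since $\rho_y$ kills the invariant ideal $J$, every translate $g\rho_y=\rho_y\circ\gamma_g^{-1}$ kills $h_-$. So $(g\rho_y)(h)\ge0$, which is (1.2).

**(2)⇒(3).** Suppose that a confined family exists, and define $h$ by (3.1). A $\sigma_y$-representation induced from an amenable subgroup is weakly contained in the regular one. So each $\rho_y$ defines a representation of $C_y$, and hence of $C$.

Let $J_0=\bigcap_{g\in G,\,y\in V}\ker(g\rho_y)$, and let $J_1$ be the ideal of $C$ generated by $C_0(GV)$. Both are invariant and contain $h_-\ne0$. An element of $Z\cap J_0$ vanishes on $GV$, and an element of $Z\cap J_1$ vanishes off $GV$. Hence $J_0\cap J_1$ violates (2). ∎

## 4. A subgroup of Zalesskii type

Call a conjugation-invariant function $f:R\to[0,\infty)$ on a group $R$ a *Bessel function* if $\sum_{s\in gM}f(s)\le1$ for all $g\in R$ whenever $M\le R$ and $f$ vanishes on $M\setminus\{e\}$. The restriction of a Bessel function to a subgroup is again a Bessel function.

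Let $R$ be virtually solvable. Put $R_0=R$, let $R_1$ be the largest solvable normal subgroup, and put $R_{i+1}=[R_i,R_i]$ for $i\ge1$. Write the $R$-modules $W_i=R_i/R_{i+1}$, $i\ge1$, additively. Define characteristic subgroups
$$Q=\{g\in R:(g-1)W_i\text{ is finite for all }i\ge1\},\qquad \mathfrak z(R)=FC(Q).$$
If $R$ is FC-hypercentral but not virtually solvable, put $\mathfrak z(R)=FC(R)$. In both cases $\mathfrak z(R)$ is an FC-group.

**Lemma 4.1.** *Let a virtually solvable group $S$ act on a nonzero abelian group $W$, with $(g-1)W$ finite for every $g\in S$. Then some nonzero element has a finite orbit.*

*Proof.* We may assume that $S$ is solvable and acts nontrivially, and we induct on its derived length. The group $W$ has nonzero torsion, so we may replace it by its $p$-torsion subgroup $\{w:pw=0\}\neq0$ for some prime $p$.

By induction, $W$ contains a finite simple submodule for $S'=[S,S]$. Replace $W$ by the sum of all these submodules.

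Suppose that $W^{S'}\ne0$. The abelian group $S/S'$ acts on it. Either this action is trivial, or some $(g-1)W^{S'}$ is a nonzero finite invariant subgroup.

Suppose instead that $W^{S'}=0$. Each $S'$-isotypic component is finite, since a single element of $S'$ acts nontrivially on all of its simple summands. The abelian group $S/S'$ permutes the components. Each $g$ moves only finitely many of them, because $(g-1)W$ is finite. The set of components moved by $g$ is $S$-invariant. So either every component is invariant, or some finite nonempty set of components is invariant. In both cases $W$ has a nonzero finite invariant subgroup. ∎

**Proposition 4.2.** *Let $R$ be virtually solvable or FC-hypercentral. A Bessel function that vanishes on $\mathfrak z(R)\setminus\{e\}$ vanishes on $R\setminus\{e\}$.*

*Proof.* First let $S$ be any FC-hypercentral group, with upper FC-central series $(S_\beta)$, and let $f$ be a Bessel function vanishing on $FC(S)\setminus\{e\}$. Suppose that $f$ vanishes on $S_\beta\setminus\{e\}$, and let $g\in S_{\beta+1}$. The class of $g$ lies in finitely many cosets of $S_\beta$, so $f$ is summable on it. If $f(g)\neq0$, the class is finite, and then $g=e$. By transfinite induction, $f$ vanishes on $S\setminus\{e\}$.

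Now let $R$ be virtually solvable. In a nontrivial quotient of $Q$, consider the last nontrivial image of a group $Q\cap R_i$. It is either finite or a subquotient of the module $W_i$. By Lemma 4.1, the quotient has nontrivial FC-centre. Hence $Q$ is FC-hypercentral, and by the first paragraph $f$ vanishes on $Q\setminus\{e\}$.

We finish by downward induction on $i$. Suppose that $f$ vanishes on $R_{i+1}\setminus\{e\}$, and let $g\in R_i$ satisfy $f(g)\ne0$. The $R_{i+1}$-conjugates of $g$ lie in $gR_{i+1}$, so there are finitely many. Thus $g$ centralizes a finite-index subgroup of $R_{i+1}$, and $(g-1)W_j$ is finite for $j>i$. For $1\le j\le i$, the element $g\in R_j$ acts trivially on $W_j$. So $g\in Q$, and therefore $g=e$. ∎

Write $\operatorname{Rad}$ for the amenable radical. Consider two conditions on a countable group $G$:

- **(T1)** every amenable subgroup is virtually solvable or FC-hypercentral;
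- **(T2)** $N/\operatorname{Rad}N$ is C\*-simple for every $N\le G$.

All groups in Theorem B satisfy both conditions. This is clear for virtually solvable and for FC-hypercentral groups.

For class (L), amenable subgroups are virtually solvable by [Tits, Theorems 1 and 2]. In positive characteristic one uses here that the algebraic elements of a finitely generated field form a finite field. It follows that $\operatorname{Rad}N$ is Zariski closed in $N$, so $N/\operatorname{Rad}N$ is linear. For class (P), this quotient has only countably many amenable subgroups. A group with trivial amenable radical is C\*-simple if it is linear or has countably many amenable subgroups [BKKO, §6]. This gives (T2).

Under (T1), put $\mathfrak z(N)=\mathfrak z(\operatorname{Rad}N)$. The maps $\operatorname{Rad}$ and $\mathfrak z$ on the space of subgroups of $G$ commute with conjugation.

They are also Borel. An element $g\in N$ lies in $\operatorname{Rad}N$ exactly when every finite set of its $N$-conjugates generates an amenable group. An element of a virtually solvable group $R$ lies in $R_1$ exactly when its normal closure is solvable. These conditions, virtual solvability itself, and the remaining steps in the definition of $\mathfrak z$ involve only quantifiers over countable sets.

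## 5. Proof of Theorem B

Assume that $G$ is countable and satisfies (T1) and (T2).

### A single fibre

Let $M$ be an FC-group with a cocycle $\sigma$. In the twisted group ring, every conjugation orbit spans a finite-dimensional space. Averaging with an invariant mean therefore defines a conditional expectation $\Theta$ of $C^*(M,\sigma)$ onto its centre, and $\Theta$ preserves every trace.

If $\lambda(s)$ commutes with $\lambda(C_M(s))$, then $\Theta(\lambda(s))$ is the average of $\lambda(t)\lambda(s)\lambda(t)^*$ over a transversal of $C_M(s)$. Otherwise $\Theta(\lambda(s))=0$. So the centre is the closed span of those finite sums
$$\sum_{t\in T}\lambda(t)\lambda(s)\lambda(t)^* \tag{5.1}$$
that are central.

**Lemma 5.1.** *Let $N\le G$, $R=\operatorname{Rad}N$ and $M=\mathfrak z(N)$, and let $\sigma$ be a cocycle on $N$. Let $E_R:C^*_r(N,\sigma)\to C^*(R,\sigma)$ be the canonical expectation.*

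1. *If $c$ lies in a proper ideal of $C_r^*(N,\sigma)$, then $\|1-E_R(c)\|\ge1$.*
2. *Every nonzero ideal of $C^*(R,\sigma)$ contains a nonzero element of the centre of $C^*(M,\sigma)$.*

*Proof.* (1) We follow [BK]. By (T2) and [KK], $N/R$ acts freely on the Furstenberg boundary $\partial=\partial_FN=\partial_F(N/R)$. Choose an $N$-equivariant ucp map $\psi:C_r^*(N,\sigma)\to C(\partial)$ killing the ideal, and extend it equivariantly to $C(\partial)\rtimes_{\sigma,r}N$.

By rigidity the extension fixes $C(\partial)$. Hence $\psi(\lambda(g))$ is supported on the fixed points of $g$, and it vanishes for $g\notin R$. So $\psi=\psi E_R$ and $\psi(1-E_R(c))=1$.

(2) Suppose that an ideal $K$ meets that centre trivially. The states that kill $K$ and agree with the canonical trace on that centre form a nonempty compact convex $R$-invariant set. Since $R$ is amenable, this set contains a trace $\tau$. Using $\Theta$, we see that $\tau$ is canonical on $C^*(M,\sigma)$.

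By Bessel's inequality in the GNS space, $g\mapsto|\tau(\lambda(g))|^2$ is a Bessel function. Proposition 4.2 shows that $\tau$ is the canonical trace. This trace is faithful, so $K=0$. ∎

### The space $\widehat Y$

Put $R_y=\operatorname{Rad}N_y$ and $M_y=\mathfrak z(N_y)$. Let $r_g,m_g\in Z$ be the projections that agree generically with the indicators of the Borel sets $\{y:g\in R_y\}$ and $\{y:g\in M_y\}$.

By density, $\{g:r_g(y)=1\}$ and $\{g:m_g(y)=1\}$ are subgroups of $N_y$ for every $y$, and they depend equivariantly on $y$. We obtain invariant C\*-subalgebras
$$C^M=\overline{\operatorname{span}}\bigcup_gZm_gw_g\ \subseteq\ C^R=\overline{\operatorname{span}}\bigcup_gZr_gw_g\ \subseteq\ C.$$
Let $D=C(\widehat Y)$ be the centre of $C^M$. It contains $Z$.

For generic $y$ we claim that
$$\inf_{q(y)=1}\|qa\|=\|a_y\|\quad(a\in C^R),\qquad \{d_y:d\in D\}=Z(C^*(M_y,\sigma_y)), \tag{5.2}$$
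where $q$ runs over projections of $Z$.

The infimum is the norm in the quotient of $C^R$ by the ideal generated by $\{z:z(y)=0\}$. This quotient is generated by a $\sigma_y$-representation of $R_y$, and it maps canonically onto $C^*_r(R_y,\sigma_y)$. Since $R_y$ is amenable, this map is an isomorphism. This proves the first formula.

For the second, put $v_g=m_gw_g$ and consider the countably many finite sums $a=\sum_{t\in T}v_tv_sv_t^*$. For each of them, the set of $y$ such that $[a,v_g]_y=0$ for all $g$ is closed. A generic $y$ lies in the boundary of none of these sets. For such $y$, if $a_y$ is central in $C^*(M_y,\sigma_y)$, then $qa\in D$ for some $q$ with $q(y)=1$. Together with (5.1), this proves (5.2).

In particular, the generic fibres of $\widehat Y$ are as stated in the theorem.

### The criterion

Proper closed invariant subsets of $\widehat Y$ that map onto $Y$ correspond to nonzero invariant ideals of $D$ that meet $Z$ trivially. By Theorem A, it suffices to show that $D$ has such an ideal if and only if $C$ does.

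Let $I$ be such an ideal of $D$. Since $w_gd=\gamma_g(d)w_g$ for $d\in D$, the closed span $J$ of $IC$ is an invariant ideal of $C$. If $z\in J\cap Z$ and $(e_i)$ is an approximate unit of $I$, then $z=\lim e_iz\in I$. So $J\cap Z=0$.

Conversely, let $J$ be a nonzero invariant ideal of $C$ with $J\cap Z=0$. The formula $zw_g\mapsto zr_gw_g$ induces the expectation onto a subgroup algebra in each $C_y$. By (2.1) it defines an equivariant conditional expectation $\mathcal E:C\to C^R$. It is faithful because $E\mathcal E=E$. Thus $J'=\overline{\mathcal E(J)}$ is a nonzero invariant ideal of $C^R$.

*We have $J'\cap Z=0$.* Otherwise $\|1_U-\mathcal E(c)\|<1$ for some $c\in J$ and some nonempty clopen set $U$. By Lemma 5.1(1), $c_y$ generates $C_y$ as an ideal for generic $y\in U$. For each such $y$ there is a finite sum $c'=\sum a_icb_i\in J$, with $a_i,b_i$ in the $\mathbb Q(i)$-span of the $w_g$, such that $\|1-c'_y\|\le\frac12$.

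There are countably many such sums, and each inequality is a closed condition on $y$. By Baire's theorem, one of them holds on a nonempty clopen set $U'$. Then (2.1) gives $1_{U'}\in J$, a contradiction.

*We have $J'\cap D\ne0$.* By lower semicontinuity, $J'$ has nonzero image in $C_y$ for all $y$ in a nonempty open set. Choose a generic $y$ in this set. By Lemma 5.1(2) and (5.2), there are $c\in J'$ and $d\in D$ with $c_y=d_y$ of norm one. By (5.2), $\|q(d-c)\|<\frac12$ for some $q$ with $q(y)=1$, whereas $\|qd\|\ge1$. So the map $D\to C^R/J'$ is not isometric, and hence not injective.

Thus $J'\cap D$ is the required ideal. The statement on twisted group algebras is the case $A=\mathcal K(\ell^2G)$ described in the introduction. ∎

## 6. Proof of Theorem C

**Proposition 6.1.** *Let $G$ be a countable group satisfying (T1). Suppose that $\mathcal P$ is a countable conjugation-invariant family of subgroups such that*

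- *every FC-subgroup of $G$ lies in a least member of $\mathcal P$, and*
- *$P\le FCH(N_G(P))$ for every $P\in\mathcal P$, where $N_G(P)$ is the normalizer.*

*Then, for every $G$-C\*-algebra, (K) implies uniqueness of the pseudo-expectation.*

Countable FC-hypercentral groups are the case $\mathcal P=\{G\}$.

*Proof.* Let $\phi$ be a noncanonical pseudo-expectation, and use the notation of Lemma 2.3. The open set $O=\bigcup_{g\ne e}\{f_g\ne0\}\subseteq X$ is nonempty. For each $\xi$, the map $g\mapsto f_g(\xi)$ is a Bessel function on the amenable group $G_\xi$, and it vanishes off $G_\xi$. By Proposition 4.2, for each $\xi\in O$ there is $r\in\mathfrak z(G_\xi)\setminus\{e\}$ with $f_r(\xi)\ne0$.

Let $X_P$ be the Borel set of those $\xi$ for which $P$ is the least member of $\mathcal P$ containing $\mathfrak z(G_\xi)$. Let $U_P$ be the clopen set that agrees with it generically. The sets $U_P$ are pairwise disjoint, and $gU_P=U_{gPg^{-1}}$.

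A generic point of $O$ lies in $X_P\cap U_P$ for some $P$. Put $U=U_P$ and $L=N_G(P)$. Then $U$ is $L$-invariant, $gU\cap U=\emptyset$ for $g\notin L$, and $f_r|_U\ne0$ for some $r\in FCH(L)\setminus\{e\}$.

Let $(L_\beta)$ be the upper FC-central series of $L$, with $L_0=\{e\}$. Choose such an $r$ in the earliest possible term, which is necessarily of the form $L_{\beta+1}$. The $L$-conjugacy class $\mathcal C$ of $r$ lies in finitely many cosets of $L_\beta$, say $n$. Lemma 2.3(3) gives
$$\sum_{s\in\mathcal C}f_s\le n\quad\text{on }U.$$
Choose $\varepsilon>0$ so that the clopen sets
$$V_s=\overline{\{\xi\in U:f_s(\xi)>\varepsilon\}}\qquad(s\in\mathcal C)$$
are nonempty. No point lies in more than $n/\varepsilon$ of them. Choose $F\subseteq\mathcal C$ of maximal size with $V=\bigcap_{s\in F}V_s\ne\emptyset$.

If $gV\cap V\ne\emptyset$, then $g\in L$, and maximality gives $gFg^{-1}=F$. Hence $gV=V$. So the translates of $V$ are equal or disjoint, and the stabilizer $H$ of $V$ permutes the finite set $F$ by conjugation.

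Any $s\in F$ fixes $V$ pointwise, so $s\in FC(H)\setminus\{e\}$. The element $x_sf_s^{-1/2}1_V$ is a $C_H(s)$-invariant unitary of $B_G1_V$ that implements $\alpha_s$. Thus (K) fails for $B_G$, and by (F4) it fails for $A$. ∎

**Lemma 6.2.** *Let $L$ have no nontrivial amenable ICC subgroup, and let $W$ be an abelian normal subgroup. If $W$ is finitely generated or $L$ is of class (L), then $W\le FCH(L)$.*

*Proof.* We first find a finite $L$-invariant series in $W$ whose factors are each of one of two kinds:

- $L$ acts on the factor through a finite group; or
- the factor embeds equivariantly, as a spanning subgroup, in a finite-dimensional representation of $L$ over a finitely generated field.

If $W$ is finitely generated, use its torsion subgroup and $W\otimes\mathbb Q$.

If $L\le GL_n(k)$, let $\mathcal A$ be the $k$-span of $W$ and $\mathfrak n$ its nilradical. Use the subgroups $W\cap(1+\mathfrak n^j)$, $j\ge1$. The top factor embeds in the units of $\mathcal A/\mathfrak n$, an algebra with finitely many $k$-automorphisms. The other factors embed in the spaces $\mathfrak n^j/\mathfrak n^{j+1}$.

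Only finitely many roots of unity have degree below a given bound over a finitely generated field. So there is $m\ge1$ with the following properties for all $t\in L$: the power $t^m$ acts trivially on factors of the first kind, and every root of unity occurring as an eigenvalue of $t$ in one of the representations has order dividing $m$. Let $d$ be the number of factors plus the sum of the dimensions.

Fix $t\in L$, write $W$ additively, and put $T=(t^m-1)^d$. By descending the series, we see that $T$ kills every element that is killed by some $(t^j-1)^i$ with $i,j\ge1$. If $Tw$ is fixed by $t^j$, then $w$ is killed by $(t^{jm}-1)^{d+1}$, so $Tw=0$. Thus $t^j-1$ is injective on $TW$ for every $j\ne0$.

Suppose that $TW\ne0$. Its nonzero elements have infinite $t$-orbits. Every element $wt^j$ with $w\in TW$ and $j\ne0$ has infinitely many $TW$-conjugates. So $\langle TW,t\rangle$ is a nontrivial metabelian ICC group, a contradiction.

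Hence $(t^m-1)^d=0$ on $W$ for all $t\in L$. In each of the representations, $L$ therefore has only finitely many characteristic polynomials. The Zariski identity component of its image is then unipotent, and it has finite index. By Kolchin's theorem, our series refines to a finite invariant series on whose factors $L$ acts through finite groups. So $W\le FCH(L)$. ∎

*Proof of Theorem C.* The implication (1)⇒(2) is trivial.

(2)⇒(3). Let $H\le G$ be nontrivial, amenable and ICC, and let $A=c_0(G/H)$. Then $A\rtimes_rG\cong\mathcal K(\ell^2(G/H))\otimes C_r^*(H)$ is prime and not simple. Primeness gives (K), by (F4). Since $A$ has no nontrivial invariant ideal, IP fails.

(3)⇒(1). By (F3) and (F4), uniqueness implies IP and IP implies (K). It remains to construct a family $\mathcal P$ as in Proposition 6.1.

Every FC-subgroup $M\le G$ has centre of finite index. Indeed, its centre is the centralizer in $M$ of finitely many elements of $M$: generators in class (P), and a basis of the linear span of $M$ in class (L).

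In class (P), let $\mathcal P$ consist of all FC-subgroups. In class (L), let it consist of the FC-subgroups that are Zariski closed in $G$. The latter family is countable because $k$ is, and it contains the closure of every FC-subgroup, since that closure again has centre of finite index.

For $P\in\mathcal P$, Lemma 6.2 gives $Z(P)\le FCH(N_G(P))$. Since $P/Z(P)$ is finite, $P\le FCH(N_G(P))$. ∎

**Example 6.3.** Let $G=\mathrm{Heis}(\mathbb Z)\rtimes\mathbb Z$, where the generator induces a hyperbolic automorphism of $\mathbb Z^2$. This polycyclic group has the ICC quotient $\mathbb Z^2\rtimes\mathbb Z$, so it is not FC-hypercentral.

A subgroup $S$ either meets the centre of $\mathrm{Heis}(\mathbb Z)$ nontrivially or has cyclic intersection with $\mathrm{Heis}(\mathbb Z)$. It follows that every nontrivial $S$ has a nontrivial cyclic normal subgroup, and so is not ICC. Thus (K) characterizes IP for $G$.

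## 7. Proof of Theorem D

We construct a minimal affine action on a compact abelian group that is not uniquely ergodic.

**Lemma 7.1.** *Let a finite 2-group $H$ act affinely on a finite affine space $S$ over $\mathbb F_2$, and let $\varepsilon>0$. There are a finite elementary abelian 2-group $\Omega$, a finite affine $(H\times\Omega)$-space $S'$ and an $H$-equivariant affine map $\pi:S'\to S$ such that:*

1. *$\pi$ maps every $\Omega$-orbit onto $S$;*
2. *for every $H$-invariant probability measure $\mu$ on $S$, there is an $(H\times\Omega)$-invariant probability measure $\mu'$ on $S'$ with $\pi_*\mu'\ge(1-\varepsilon)\mu$.*

*Proof.* Since $H$ is a 2-group, there are coordinates $S=\mathbb F_2^d$ in which
$$(hx)_i=x_i+\ell_{h,i}(x_1,\dots,x_{i-1}),$$
with each $\ell_{h,i}$ affine. Choose a nontrivial finite elementary abelian 2-group $\Lambda$ with $(1-1/|\Lambda|)^d\ge1-\varepsilon$, and put $\Omega=\Lambda^d$.

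Let $S'$ be the affine space of maps $f=(f_1,\dots,f_d):\Omega\to S$ such that $f_i$ depends only on $\omega_1,\dots,\omega_i$ and
$$\sum_{\omega_i\in\Lambda}f_i(\omega_1,\dots,\omega_i)=1\quad\text{in }\mathbb F_2,\qquad\text{for all }\omega_1,\dots,\omega_{i-1}.$$
Define
$$((h,\eta)f)(\omega)=h(f(\omega+\eta)),\qquad \pi(f)=f(0).$$
This action preserves $S'$, because $h$ adds to $f_i$ a function independent of $\omega_i$, and $|\Lambda|$ is even.

For fixed earlier variables, $f_i$ takes both values as $\omega_i$ varies. Choosing the variables successively shows that every $f\in S'$ is surjective. This is (1).

For $x\in S$, define $f^x\in S'$ by $f^x_i(\omega)=x_i+1_{\{0\}}(\omega_i)$. Let $\mu'$ be the law of $(h,\eta)f^x$, where $x$ has law $\mu$ and $(h,\eta)$ is uniform and independent of $x$. If all $\eta_i\ne0$, then $\pi((h,\eta)f^x)=hx$. This event has probability at least $1-\varepsilon$ and is independent of $hx$, which has law $\mu$. This is (2). ∎

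**The action.** Start with $S_0=\mathbb F_2$ and $H_0=\{e\}$. Apply the lemma repeatedly, with $\prod_n(1-\varepsilon_n)\ge\frac34$, to obtain spaces $S_n$ and groups $H_{n+1}=H_n\times\Omega_n$. The elementary abelian 2-group $H=\bigcup H_n$ acts by affine homeomorphisms on $S=\varprojlim S_n$. By (1), every orbit projects onto every $S_n$, so the action is minimal.

Fix $a\in S_0$. Starting from $\delta_a$, part (2) gives $H_n$-invariant measures on $S_n$ that assign mass at least $\frac34$ to the fibre over $a$. Lift them to $S$ and take a weak\* cluster point. It is $H$-invariant and has the same property. The two choices of $a$ give two distinct invariant probability measures.

Replace $H$ by the quotient that acts faithfully. Since $H$ is abelian, the fixed-point set of each element is closed and invariant, so the action is now free. Therefore $A=C(S)\rtimes_rH$ is simple. The two invariant measures give distinct tracial states on $A$.

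**The cocycle.** Choose an origin in $S$, making it a compact abelian group of exponent 2 with countable dual $\widehat S$. Each element of $H$ sends characters to characters, up to sign. So the unitaries $\pm\psi\lambda_h$, for $\psi\in\widehat S$ and $h\in H$, form a central extension by $\{\pm1\}$ of the countable metabelian group
$$\Gamma=\widehat S\rtimes H.$$
They span a dense subalgebra of $A$. Haar measure gives a faithful trace on $A$ that vanishes on $\psi\lambda_h$ unless $\psi=1$ and $h=e$. Hence $A\cong C^*_r(\Gamma,\sigma)$, where $\sigma$ is the $\{\pm1\}$-valued cocycle of the extension.

**The pseudo-expectations.** Let $\Gamma$ act on $A$ by conjugation with the canonical unitaries $u_g$. Since $\sigma^2=1$, the assignments $a\mapsto a\otimes1$ and $\lambda_g\mapsto u_g\otimes u_g$ identify $A\rtimes_r\Gamma$ with the simple algebra $A\otimes_{\min}A$. For every tracial state $\tau$ on $A$, the map $\mathrm{id}\otimes\tau$ is an equivariant conditional expectation onto $A$. Distinct traces give distinct pseudo-expectations. ∎
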